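\documentclass[11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\II}{\mathbb I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\un}{\underline n}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf 1_{#1}}

\begin{document}

\title[Variation and jumps of multi-parameter Radon averages]
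{Discrete analogues in harmonic analysis:\\ Variation and jumps of multi-parameter Radon averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $r$-variational inequality on $\ell^p$ for discrete polynomial Radon averages over rectangles with $k$ independent side lengths, for every $k$ and in the sharp ranges $1<p<\infty$ and $r>2$. The variation is taken over all increasing chains of rectangles. We also obtain the oscillation inequality with no lacunarity assumption, and the endpoint jump inequality for $k=2$. For $k\ge3$ the jump inequality is proved with a logarithmic loss. The main new tool is a L\'epingle inequality for multi-parameter martingales.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}
In one parameter, the convergence of ergodic averages is measured by oscillations, by $r$-variations and by jumps. In several parameters only the first of these has been available. This paper develops the other two.

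Let $P:\ZZ^k\to\ZZ^d$ be a polynomial mapping with integer coefficients. Write $[N]:=\{1,\dots,N\}$, and let $\EE_{y\in Y}$ be the average over a finite set $Y$. The \emph{multi-parameter Radon averages} are
\[
A_M^Pf(x):=\EE_{m\in[M_1]\times\dots\times[M_k]}f(x-P(m)),\qquad x\in\ZZ^d,\quad M\in\ZZ_+^k.
\]
We write $s\preceq t$ if $s_i\le t_i$ for all $i$, and call a finite sequence $t_0\preceq\dots\preceq t_N$ a \emph{chain}. For a family $a=(a_t)$ indexed by a subset of $\ZZ^k$, and a chain $I=(I_0,\dots,I_J)$, put
\begin{align*}
V^r(a)&:=\sup_{N}\sup_{t_0\preceq\dots\preceq t_N}\Big(\sum_{j=1}^N|a_{t_j}-a_{t_{j-1}}|^r\Big)^{1/r},\\
N_\lambda(a)&:=\sup\{N:\text{ some chain } t_0\preceq\dots\preceq t_N \text{ has } |a_{t_j}-a_{t_{j-1}}|\ge\lambda\text{ for all }j\in[N]\},\\
O_I(a)&:=\Big(\sum_{j=1}^J\sup_{I_{j-1}\preceq s\preceq t\preceq I_j}|a_t-a_s|^2\Big)^{1/2}.
\end{align*}
Finally, let $L_k(N):=(\log(3+N))^{\max(k-2,0)}$, so that $L_1=L_2=1$.

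\begin{theorem}\label{thm:main}
Let $d,k\in\ZZ_+$ and $p\in(1,\infty)$. There is a constant $C$, depending only on $k$, $p$ and the degree of $P$, such that for all $f\in\ell^p(\ZZ^d)$ the family $Af:=(A_M^Pf:M\in\ZZ_+^k)$ has the following properties.
\begin{enumerate}
\item[(i)] (Variational inequality.) For every $r\in(2,\infty)$,
\begin{equation}\label{eq:var}
\|V^r(Af)\|_p\le C\Big(\frac r{r-2}\Big)^{\max(k-1,1)}\|f\|_p.
\end{equation}
\item[(ii)] (Jump inequality.) For every $\lambda>0$,
\begin{equation}\label{eq:jump}
\bigg\|\frac{\lambda N_\lambda(Af)^{1/2}}{L_k(N_\lambda(Af))}\bigg\|_p\le C\|f\|_p.
\end{equation}
\item[(iii)] (Maximal and full oscillation inequalities.) For every chain $I$ in $\ZZ_+^k$,
\begin{equation}\label{eq:osc}
\big\|\sup_M|A_M^Pf|\big\|_p+\|O_I(Af)\|_p\le C\|f\|_p.
\end{equation}
\end{enumerate}
\end{theorem}

Calder\'on's transference principle \cite{Cal} turns this into an ergodic theorem.

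\begin{theorem}\label{thm:erg}
Let $T_1,\dots,T_d$ be commuting invertible measure-preserving transformations of a $\sigma$-finite measure space $X$, and let $p\in(1,\infty)$. Then \eqref{eq:var}--\eqref{eq:osc} hold on $L^p(X)$ for the averages
\[
\EE_{m\in[M_1]\times\dots\times[M_k]}f\big(T_1^{P_1(m)}\cdots T_d^{P_d(m)}x\big),\qquad M\in\ZZ_+^k.
\]
\end{theorem}

A family with $N_\lambda(a)<\infty$ for all $\lambda>0$ converges as $\min_iM_i\to\infty$. So Theorem \ref{thm:erg} contains the solution of the multi-parameter Bellow--Furstenberg problem given by Hejna-{\L}y\.zwa, Kim, Langowski, Mirek, Song and Wright \cite{H}. Both theorems rest on a martingale inequality.

\begin{theorem}[Multi-parameter L\'epingle inequality]\label{thm:mart}
Let $(\mathcal F^i_n)_{n\in\NN}$, $i\in[k]$, be filtrations of a probability space whose conditional expectations $E^i_n$ commute, and let $p\in(1,\infty)$. Then \eqref{eq:var} and \eqref{eq:jump} hold, with $C=C(k,p)$, for the family $(E^1_{t_1}\cdots E^k_{t_k}f:t\in\NN^k)$ in place of $Af$.
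\end{theorem}

We comment on these statements.
\begin{enumerate}
\item[1.] The main theorem of \cite{H} is \eqref{eq:osc} with $M$ and $I$ confined to a lacunary grid, with $I$ strictly increasing in every coordinate, and with a constant depending on the grid. Its proof is written out for $k=2$. The passage to general $k$ and the removal of lacunarity are asserted there without details. We treat every $k$ directly, and assume no result of \cite{H}.
\item[2.] The main advance is in (i) and (ii), where the chain may depend on the point $x$. The existence of a multi-parameter theory of variations and jumps is left open in \cite[Section 4]{H}, and is recorded as open even for martingales in \cite[Section 1]{KLMP}. To our knowledge (i) and (ii) are new already for $k=d=2$ and $P(m)=m$.
\item[3.] The ranges of $p$ and $r$ cannot be enlarged. For $k=d=1$ and $P(m)=m$ the variational inequality fails if $r=2$ (see \cite{JW}), and also if $p=1$ or $p=\infty$.
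\item[4.] For $k=2$, Theorem \ref{thm:main} gives all three inequalities of the one-parameter theory without loss. For $k\ge3$ we have not been able to decide whether the factor $L_k$ in \eqref{eq:jump} can be removed. It enters only through the martingale estimate in Proposition \ref{prop:mart}.
\end{enumerate}

\subsection{A brief history}
For $k=1$, Theorem \ref{thm:mart} is due to L\'epingle \cite{Le}, and to Pisier and Xu \cite{PX} at the endpoint. Bourgain \cite{B} brought it into ergodic theory in his work on polynomial averages; see also \cite{JKRW}. For one-parameter discrete Radon averages, the variational, jump and oscillation inequalities in the full range are proved in \cite{MST}, \cite{MSZ} and \cite{MSS} respectively. A recent approach by duality, for totally ordered index sets, appears in \cite{LMWW}.

In several parameters, the maximal and square function inequalities for martingales go back to Cairoli \cite{Cai} and M\'etraux \cite{Me}. Oscillations of operators with a product structure are studied in \cite{JRW,MSzW}. For continuous Radon averages the maximal inequality is due to Ricci and Stein \cite{RS}, and the oscillation inequality to Kosz, Langowski, Mirek and Plewa \cite{KLMP}. The latter paper also bounds a multi-parameter $2$-variation, for error terms with cancellation along every axis. In the discrete setting, Bourgain, Mirek, Stein and Wright \cite{BMSW} proved the maximal and lacunary oscillation inequalities for $d=1$, and \cite{H} removed the restriction on $d$.

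\subsection{Overview of the proof}
L\'epingle's argument stops a martingale at its first jump. In a partially ordered set there may be arbitrarily many incomparable first jumps. In Section \ref{sec:mart} we therefore cut the parameter space into random layers. Beyond a layer, the part of the martingale accumulated below it is an alternating sum of martingales with fewer parameters, and this permits an induction on $k$. Stopping on random regions is classical in the two-parameter theory; see Wong and Zakai \cite{WZ}.

Section \ref{sec:IW} introduces an algebra of families of multipliers to which the martingale estimates transfer. Sections \ref{sec:circle}--\ref{sec:minor} run the circle method inside this algebra. Maximal bounds for the error terms, as in \cite{H}, would not be enough, because a chain can move through many scales while its smallest side stays fixed.

Three ideas in that part are adapted from earlier work. The separation of small and large scales in Lemma \ref{lem:cutoff} follows \cite{MST,MSZ}. The inclusion--exclusion formula \eqref{eq:IE} follows \cite{RS,KLMP}. The counting argument in Section \ref{sec:minor} is a form of the major-arc rigidity found in \cite{H}; we apply it to one frequency coordinate at a time, so that it works for all $k$.

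\section{Notation and basic tools}

\subsection{Conventions}
We write $\NN=\{0,1,\dots\}$ and $e(z)=e^{2\pi iz}$, identify $\TT$ with $[-1/2,1/2)$, and let $\|z\|$ be the distance from $z\in\RR$ to $\ZZ$. The operator with Fourier multiplier $\fm$ is $T[\fm]$. We fix a smooth $\eta$ with $\ind{[-1/4,1/4]}\le\eta\le\ind{[-1/2,1/2]}$. We also fix $d_0\in\ZZ_+$ and put
\[
\Gamma:=\{0,\dots,d_0\}^k\setminus\{0\},\qquad t^\Lambda:=(t_1^{\gamma_1}\cdots t_k^{\gamma_k})_{\gamma\in\Lambda}\quad\text{for }\Lambda\subseteq\Gamma.
\]
Implied constants may depend on $k$, $d_0$ and the Lebesgue exponents. An estimate containing $2^{\eps l}$ holds for every $\eps>0$, with a constant depending on $\eps$.

\subsection{Seminorms}
For a family $a=(a_t)_{t\in\II}$ in a Hilbert space, where $\II\subseteq\ZZ^k$, let
\[
W_N(a):=N^{-1/2}\sup_{t_0\preceq\dots\preceq t_N}\sum_{j=1}^N|a_{t_j}-a_{t_{j-1}}|.
\]
\emph{Throughout, $\cN$ denotes either $O_I$ or $W_N/L_k(N)$, and all estimates are uniform in $I$ and $N$.} We put $\cN^*(a):=\sup_t|a_t|+\cN(a)$. By the inequalities of Khintchine and Minkowski, a bound $\|\cN^*(T_tf)\|_p\lesssim\|f\|_p$ for linear operators $T_t$ extends from scalar to $\ell^2$-valued $f$.

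\begin{lemma}\label{lem:W}
Let $(T_t)_{t\in\II}$ be linear operators with $\|W_N(T_tf)\|_p\lesssim L_k(N)\|f\|_p$ for all $N$ and all $p\in(1,\infty)$. Then $(T_tf)$ satisfies \eqref{eq:var} and \eqref{eq:jump}.
\end{lemma}

\begin{proof}
The $N$ largest increments along a chain are increments of a chain with $2N$ steps. So the $N$-th largest is at most $(2/N)^{1/2}W_{2N}$. Hence $V^r\lesssim\sum_{j\ge0}2^{-j(1/2-1/r)}W_{2^{j+1}}$, which gives \eqref{eq:var}. In particular $N_\lambda$ is finite almost everywhere.

Put $\alpha_j:=\lambda2^{j/2}/L_k(2^j)$. Every interval $[u,2u]$ contains $\alpha_j$ for $O(1)$ indices $j$. If $N_\lambda\ge2^j$, then $W_{2^j}/L_k(2^j)\ge\alpha_j$. Choose $1<p_1<p<p_2<\infty$ and split $f$ at height $\alpha_j$. The $p$-th power of the left side of \eqref{eq:jump} is then at most a constant times
\[
\sum_j\alpha_j^p\,|\{N_\lambda\ge2^j\}|\lesssim\sum_j\Big(\alpha_j^{p-p_1}\int_{|f|>\alpha_j}|f|^{p_1}+\alpha_j^{p-p_2}\int_{|f|\le\alpha_j}|f|^{p_2}\Big)\lesssim\|f\|_p^p.\qedhere
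\]
\end{proof}

\subsection{Labellings}
A set $B\subseteq\II$ is \emph{convex} if $s,u\in B$, $t\in\II$ and $s\preceq t\preceq u$ imply $t\in B$. A \emph{labelling} is a map on $\II$ with convex fibres. Monotone real-valued maps are labellings, and so are tuples of labellings. A labelling of a convex subset extends to $\II$ by giving each remaining point a label of its own.

\begin{lemma}\label{lem:label}
Let $\beta$ be a labelling, let $b_t=(b_t^\iota)_\iota$ be an $\ell^2$-valued family, and let $a_t:=b_t^{\beta(t)}$. Then
\[
\cN^*(a)\le\cN(b)+3\Big(\sum_\iota\sup_t|b_t^\iota|^2\Big)^{1/2}.
\]
In particular, multiplying a scalar family by the indicator of a convex set increases $\cN^*$ by a factor of at most $3$.
\end{lemma}

\begin{proof}
Both seminorms are computed from increments over pairs $s_1\preceq t_1\preceq s_2\preceq t_2\preceq\cdots$, in a lattice norm dominated by the $\ell^2$ norm. The pairs with $\beta(s_j)=\beta(t_j)$ contribute at most $\cN(b)$. Among the other pairs the labels $\beta(s_j)$ are distinct, by convexity, and so are the labels $\beta(t_j)$.
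\end{proof}

\section{Exponential sum estimates}

For a rational point $\theta\in\TT^\Gamma$ with least common denominator $q$, let $G(\theta):=\EE_{a\in[q]^k}e(\theta\cdot a^\Gamma)$. By \cite[Chapter 2]{ACK} and \cite[Corollary 7.3]{CCW} there is $\delta_0>0$ such that
\begin{equation}\label{eq:decay}
|G(\theta)|\lesssim q^{-\delta_0},\qquad\Big|\int_{[0,1]^k}e(\zeta\cdot t^\Gamma)\,dt\Big|\lesssim|\zeta|^{-\delta_0}\quad(\zeta\in\RR^\Gamma).
\end{equation}
Apart from this we only need sums in one variable. Let $R(x)=\sum_{i=0}^{d_0}a_ix^i$ be a real polynomial, let $X\in\ZZ_+$ and let $0<\delta\le1/2$. In this section $C$ depends only on $d_0$. We use Weyl's inequality in the following form \cite[Proposition 4.3]{GT}.

\begin{proposition}\label{prop:weyl}
If $|\sum_{x\in[X']}e(R(x))|\ge\delta X$ for some $X'\le X$, then there is a positive integer $q\le\delta^{-C}$ with $\|qa_i\|\le\delta^{-C}X^{-i}$ for all $i\in[d_0]$.
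\end{proposition}

The next lemma is a variant of \cite[Lemma 4.5]{GT} which includes the constant term.

\begin{lemma}\label{lem:vino}
Let $X\ge\delta^{-C}$ and $0<\alpha\le\delta/14$. If $\|R(x)\|\le\alpha$ for at least $\delta X$ values $x\in[X]$, then there is a positive integer $q\le\delta^{-C}$ with $\|qa_i\|\le\delta^{-C}\alpha X^{-i}$ for $0\le i\le d_0$.
\end{lemma}

\begin{proof}
Let $H:=\lceil6/\delta\rceil$. The Fej\'er kernel $\sum_{|h|<H}(1-|h|/H)e(hz)$ is nonnegative, and is at least $H/3$ if $\|z\|\le\alpha$. Its average over $z=R(x)$, $x\in[X]$, is therefore at least $2$. So $|\EE_{x\in[X]}e(hR(x))|\ge1/(2H)$ for some $h\in[H]$.

By Proposition \ref{prop:weyl} there is $q\le\delta^{-O(1)}$ such that $qR=R_1+R_2$, where $R_1$ has integer coefficients and $|R_2|\le\delta^{-O(1)}$ on $[X]$. At each of the given points $R_2$ is within $q\alpha$ of an integer, and the same nearest integer $z$ occurs for at least $\delta^{O(1)}X$ of them. Since $X$ is large, we can pick $d_0+1$ of these points at mutual distances at least $\delta^{O(1)}X$. By Lagrange interpolation, the coefficients of $u\mapsto R_2(Xu)-z$ are at most $\delta^{-O(1)}\alpha$ in absolute value.
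\end{proof}

\section{Multi-parameter martingales: Proof of Theorem \ref{thm:mart}}\label{sec:mart}

By monotone convergence we may work on $\II=\{0,\dots,H\}^k$, and with functions fixed by every $E^i_H$. For $A\subseteq[k]$ put
\[
E^A_t:=\prod_{i\in A}E^i_{t_i},\qquad E_t:=E_t^{[k]},\qquad\Delta_s:=\prod_{i\in[k]}(E^i_{s_i}-E^i_{s_i-1}),\qquad\text{where }E^i_{-1}:=0.
\]
Thus $E_tf=\sum_{s\preceq t}\Delta_sf$. Applying the vector-valued inequalities of Doob and Burkholder \cite[Chapters 3 and 4]{HNVW} in one parameter after another gives the standard estimates
\begin{equation}\label{eq:DB}
\Big\|\Big(\sum_\iota\sup_t|E_tf_\iota|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_\iota|f_\iota|^2\Big)^{1/2}\Big\|_p\simeq\Big\|\Big(\sum_{\iota,s}|\Delta_sf_\iota|^2\Big)^{1/2}\Big\|_p,\qquad 1<p<\infty.
\end{equation}
By Lemma \ref{lem:W}, Theorem \ref{thm:mart} follows from the next result.

\begin{proposition}\label{prop:mart}
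For $p\in(1,\infty)$ and scalar or $\ell^2$-valued $f$ we have $\|\cN^*(E_tf)\|_p\lesssim\|f\|_p$.
\end{proposition}

\subsection{Decomposition into layers}
The following lemma is the key step. Write $\mathbf 1=(1,\dots,1)$.

\begin{lemma}\label{lem:layers}
Let $f\in L^p$ and $\delta>0$. There is a random nondecreasing map $\tau:\{-1,\dots,H\}^k\to\NN$ such that the functions
\[
g^l:=\sum_{s\in\II}\ind{\tau(s-\mathbf 1)=l}\,\Delta_sf,\qquad f^l:=\sum_{l'<l}g^{l'}\qquad(l\in\NN)
\]
have the following properties.
\begin{enumerate}
\item[(a)] $\Delta_sg^l=\ind{\tau(s-\mathbf 1)=l}\,\Delta_sf$ for all $s$ and $l$.
\item[(b)] For $t\in\II$, on the event $\{\tau(t)=l\}$,
\[
\Big|E_tf-\sum_{A\subsetneq[k]}(-1)^{k-|A|+1}E_t^Af^l\Big|\le\delta.
\]
\item[(c)] $\|\delta(\max\tau)^{1/2}\|_p\lesssim\|f\|_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tau(t):=0$ if some coordinate of $t$ equals $-1$. Now let $t\in\II$, suppose that $\tau(t')$ is defined for all $t'\preceq t$ with $t'\ne t$, and let $l_t$ be the largest of these values. Set
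\[
\tau(t):=\begin{cases}l_t+1&\text{if }\big|\sum_{s\preceq t}\ind{\tau(s-\mathbf 1)=l_t}\Delta_sf\big|>\delta,\\ l_t&\text{otherwise.}\end{cases}
\]
Then $\tau$ is nondecreasing. By induction, $\tau(t)$ is $\mathcal F^i_{t_i}$-measurable for every $i$, and (a) follows. In particular, on $\{l_t=l\}$ the sum tested above is $E_tg^l$.

Suppose that $\tau(t)=l$. Then $\tau(s-\mathbf 1)\le l$ for $s\preceq t$, so $E_tf=E_tf^l+E_tg^l$. If $l=l_t$, then $|E_tg^l|\le\delta$ by construction. If $l=l_t+1$, then $E_tg^l=0$. Moreover $\tau(s-\mathbf 1)\ge l$ for $s\succeq t+\mathbf 1$, whence
\[
\prod_{i\in[k]}(\mathrm{Id}-E^i_{t_i})f^l=\sum_{s\succeq t+\mathbf 1}\ind{\tau(s-\mathbf 1)<l}\,\Delta_sf=0.
\]
Expanding the product proves (b).

If $l<\max\tau$, then a minimal $t$ with $\tau(t)>l$ has $l_t=l$ and $|E_tg^l|>\delta$. Thus $\delta^2\max\tau\le\sum_l\sup_t|E_tg^l|^2$, and (c) follows from (a) and \eqref{eq:DB}.
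\end{proof}

For the endpoint we also need a known consequence of the uniform smoothness of $\ell^q$; compare \cite{Pi}. We include a short proof.

\begin{lemma}\label{lem:many}
Let $Y^1,\dots,Y^J$, $J\ge2$, be real martingales for a single filtration, with $Y^i_0=0$ and $|Y^i_m-Y^i_{m-1}|\le D_m$ for some random variables $D_m$. Then, for $p\in(1,\infty)$,
\[
\big\|\max_i|Y^i_H|\big\|_p\lesssim(\log J)^{1/2}\Big\|\Big(\sum_mD_m^2\Big)^{1/2}\Big\|_p.
\]
\end{lemma}

\begin{proof}
Give $\RR^J$ the $\ell^q$ norm with $q=2+\log J$, which is comparable to the maximum norm. It satisfies $|x+y|^2\le|x|^2+2\langle x^*,y\rangle+q|y|^2$, where $x^*:=\frac12\nabla|x|^2$ has dual norm $|x|$. For $S_0>0$ put
\[
y_m:=Y_m-Y_{m-1},\qquad S_m^2:=S_0^2+\sum_{n\le m}|y_n|^2,\qquad a_m^2:=|Y_m|^2+qS_m^2,\qquad u_m:=Y_m^*/a_m.
\]
The concavity of the square root and the triangle inequality give, respectively, the two bounds in
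\[
a_m-a_{m-1}-\langle u_{m-1},y_m\rangle\le3\sqrt q\,\min\big(|y_m|^2/S_{m-1},\,|y_m|\big)\le9\sqrt q\,(S_m-S_{m-1}).
\]
Sum over $m$, apply Burkholder's inequality to the scalar martingale $\sum_m\langle u_{m-1},y_m\rangle$, and let $S_0\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mart}}
We may assume that $f$ is real-valued.

\smallskip\noindent\textbf{Step 1.}
The supremum is controlled by \eqref{eq:DB}. So is the oscillation, as in \cite{MSzW}. Indeed, the functions $f_j:=(E_{I_j}-E_{I_{j-1}})f$ are sums of $\Delta_sf$ over disjoint sets of indices, and $(E_t-E_s)f=(E_t-E_s)f_j$ whenever $I_{j-1}\preceq s\preceq t\preceq I_j$.

It remains to treat $W_N$. By the Marcinkiewicz interpolation theorem it suffices to find an absolute constant $C$ such that, for all $p\in(1,\infty)$ and $\alpha>0$,
\begin{equation}\label{eq:weak}
\PP\big(W_N(E_tf)>C\alpha\big)\lesssim\alpha^{-p}L_k(N)^p\|f\|_p^p.
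\end{equation}
Apply Lemma \ref{lem:layers} with $\delta=\alpha N^{-1/2}$. By (c) we may restrict attention to the event $\{\max\tau\le N\}$. By (b),
\begin{equation}\label{eq:faces}
W_N(E_tf)\le2\alpha+\sum_{A\subsetneq[k]}W_N(F^A),\qquad\text{where }F^A_t:=(E^A_tf^l)\big|_{l=\tau(t)}.
\end{equation}

\smallskip\noindent\textbf{Step 2.}
Let $k=2$. This covers $k=1$, on taking $E^2_n=\mathrm{Id}$. Put
\[
\mathcal G:=\Big(\sum_l\sup_t|E_tg^l|^2\Big)^{1/2},\qquad D_m:=\sup_n|E^2_n(E^1_m-E^1_{m-1})f|,\qquad\mathcal D:=\Big(\sum_mD_m^2\Big)^{1/2}.
\]
By \eqref{eq:DB}, $\|\mathcal G\|_p+\|\mathcal D\|_p\lesssim\|f\|_p$. Since $\tau$ is monotone, $W_N(F^\emptyset)\le N^{-1/2}\sum_{l<N}|g^l|\le\mathcal G$. By symmetry it remains to consider $A=\{1\}$. With $X^l_m:=E^1_mf^l$, the same argument gives $W_N(F^{\{1\}})\le\mathcal G+N^{-1/2}Z$, where
\[
Z:=\sup\Big\{\sum_{j=1}^N|X^{l_j}_{m_j}-X^{l_j}_{m_{j-1}}|:\ m_0\le\dots\le m_N,\ \ 0\le l_1\le\dots\le l_N\le N\Big\}.
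\]
For fixed $m$ and $l$, the set $\{n\ge0:\tau(m-1,n-1)<l\}$ is an initial segment. So (a) yields
\begin{equation}\label{eq:dom}
|X^l_m-X^l_{m-1}|\le D_m\qquad\text{for all }l.
\end{equation}

Suppose that $Z>4N\delta+N^{1/2}\mathcal D$, and take sequences attaining $Z$. Cut each interval $[m_{j-1},m_j]$ whenever $X^{l_j}$ has moved by at least $2\delta$ since the previous cut. A complete piece ending at $m$ has increment at most $2\delta+D_m$, and each of the $N$ remainders has increment less than $2\delta$. So there are at least $N$ complete pieces. Hence there are integers $0\le\lambda_1\le\dots\le\lambda_N\le N$ and times $a_1\le b_1\le a_2\le\dots\le b_N$ with $|X^{\lambda_j}_{b_j}-X^{\lambda_j}_{a_j}|\ge2\delta$ for all $j$.

For each deterministic nondecreasing $\lambda\in\{0,\dots,N\}^N$, define stopping times of the first filtration as follows. Let $\vartheta_0:=0$, and let $\vartheta_j$ be the first $m\ge\vartheta_{j-1}$ with $|X^{\lambda_j}_m-X^{\lambda_j}_{\vartheta_{j-1}}|\ge\delta$, or $H$ if there is none. For $\omega\in\{-1,1\}^N$ put
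\[
Y^{\lambda,\omega}_m:=\sum_{j=1}^N\omega_j\big(X^{\lambda_j}_{m\wedge\vartheta_j}-X^{\lambda_j}_{m\wedge\vartheta_{j-1}}\big).
\]
These are at most $8^N$ martingales, and by \eqref{eq:dom} their differences are bounded by $D_m$. For the sequence $\lambda$ found in the previous paragraph, induction on $j$ shows that the $j$-th threshold is reached at a time $\vartheta_j\le b_j$. Thus $\max_{\lambda,\omega}Y^{\lambda,\omega}_H\ge N\delta$. By Lemma \ref{lem:many},
\[
\PP\big(N^{-1/2}Z>4\alpha+\mathcal D\big)\lesssim\big(N^{1/2}\|\mathcal D\|_p/(N\delta)\big)^p\lesssim\alpha^{-p}\|f\|_p^p.
\]
This proves \eqref{eq:weak} for $k\le2$.

\smallskip\noindent\textbf{Step 3.}
Let $k\ge3$, and assume the proposition for fewer parameters. We use the Rademacher--Menshov decomposition. For $a,b\in\NN$ let $h^{a,b}:=f^{b2^a}-f^{(b-1)2^a}$ if $b$ is odd, and $h^{a,b}:=0$ if $b$ is even. Then
\[
f^l=\sum_{0\le a\le\log_2N}h^{a,\lfloor l/2^a\rfloor},\qquad0\le l\le N.
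\]
By (a) and \eqref{eq:DB}, the $\ell^2$-valued function $h^a:=(h^{a,b})_b$ satisfies $\|h^a\|_p\lesssim\|f\|_p$. At each point of the probability space, $t\mapsto\lfloor\tau(t)/2^a\rfloor$ is a labelling. So on $\{\max\tau\le N\}$ Lemma \ref{lem:label} and its proof give
\[
W_N(F^A)\lesssim\sum_{0\le a\le\log_2N}\Big(W_N(E^A_th^a)+\Big(\sum_b\sup_t|E_th^{a,b}|^2\Big)^{1/2}\Big).
\]
Since $|A|<k$, the right side has $L^p$ norm $\lesssim\log(3+N)L_{k-1}(N)\|f\|_p=L_k(N)\|f\|_p$. With \eqref{eq:faces} this proves \eqref{eq:weak}.\qed

\section{Multi-parameter Ionescu--Wainger theory: An algebra of multipliers}\label{sec:IW}

From now on families are indexed by $M\in\ZZ_+^k$, and we write
\[
n=n(M):=(\lfloor\log_2M_i\rfloor)_{i\in[k]},\qquad\un:=\min_in_i.
\]

\subsection{Atoms}
Let $\kappa_\nu(z):=|\EE_{x\in[2^\nu]}e(xz)|^2$ for $\nu\in\NN$, and $\kappa_\nu:=1$ for $\nu<0$.

\begin{definition}
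An \emph{atom} on $\TT^\Gamma$ with $h\ge0$ factors is a family
\[
\fa_M(\xi)=\ft_{\beta(M)}(\xi)\prod_{i=1}^h\kappa_{\nu_i(M)}(v_i\cdot\xi),\qquad\nu_i(M)=\gamma^i\cdot n+c_i,
\]
where $\gamma^i\in\NN^k$, $c_i\in\ZZ$, $v_i\in\ZZ^\Gamma$, $\beta$ is a labelling, and the $\ft_\iota$ are bounded measurable functions. Put $S_\fa f:=(T[\ft_\iota]f)_\iota$, viewed as an $\ell^2$-valued function.

For a family $\fm=(\fm_M)$, let $\|\fm\|_{\cA_p}$ be the infimum of all $C$ for which there are countably many atoms $\fa^j$ such that, for all $\ell^2$-valued $f\in\ell^p$ and all $M$,
\[
\sum_j\|S_{\fa^j}f\|_p\le C\|f\|_p,\qquad T[\fm_M]f=\sum_jT[\fa^j_M]f.
\]
\end{definition}

Strictly speaking, this norm depends on a bound for the number of factors, and these bounds add under multiplication. Every atom constructed below has $O_{k,d_0}(1)$ factors, so we suppress this. We record four properties.
\begin{enumerate}
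\item[(A1)] The norm is subadditive, also for series with finitely many nonzero terms at each $M$. It is submultiplicative, since a product of atoms is an atom and $S_{\fa\fa'}=S_\fa S_{\fa'}$.
\item[(A2)] By the Marcinkiewicz--Zygmund inequality, $\|\fa\|_{\cA_p}\lesssim\|S_\fa\|_{\ell^p\to\ell^p(\ell^2)}$ for an atom $\fa$. The indicator of a convex set has norm at most $1$.
\item[(A3)] The $\cA_2$ norm does not increase if we add dummy parameters or dummy frequency variables, compose with an automorphism of the torus, or multiply by a character.
\item[(A4)] Let $\fm^x$, $x\in[X]$, be families with $\|\fm^x\|_{\cA_2}\le C$. If $\fm^x_M$ vanishes outside a set $\mathcal E_x$ independent of $M$, then
\[
\|\EE_{x\in[X]}\fm^x\|_{\cA_2}\le C\,\|\EE_{x\in[X]}\ind{\mathcal E_x}\|_\infty^{1/2}.
\]
Indeed, multiply the atoms of $\fm^x$ by $\ind{\mathcal E_x}$, and bound $\EE_x\|\ind{\mathcal E_x}\hat f\|_2$ by the Cauchy--Schwarz inequality.
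\end{enumerate}

\begin{proposition}\label{prop:transfer}
For $p\in(1,\infty)$ we have $\|\cN^*(T[\fm_M]f)\|_p\lesssim\|\fm\|_{\cA_p}\|f\|_p$.
\end{proposition}

\begin{proof}
It suffices to bound the left side by $\|F\|_p$ when $\fm=\fa$ is an atom and $F=S_\fa f$. We may restrict $M$ to a finite box, on which all $\nu_i\le H$, say. For an $\ell^2$-valued family $b$, let $\cN^\sharp(b)$ be the right side in Lemma \ref{lem:label}. Let $U_M$ be the operator with multiplier $\prod_i\kappa_{\nu_i(M)}(v_i\cdot\xi)$. By that lemma, it is enough to show that $\|\cN^\sharp(U_MF)\|_p\lesssim\|F\|_p$.

\smallskip\noindent\textbf{Step 1.}
On $Y:=\{0,\dots,2^H-1\}^h$ with the uniform measure, let $\mathsf E^i_\nu$ average the $i$-th variable over dyadic intervals of length $2^\nu$. Put $\mathsf E^i_\nu:=\mathrm{Id}$ for $\nu<0$ and $\mathsf E^i_{H+1}:=0$. For $B\subseteq[h]$ let $\mathsf E^B_M:=\prod_{i\in B}\mathsf E^i_{\nu_i(M)}$. We claim that
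\begin{equation}\label{eq:dyadic}
\|\cN^\sharp(\mathsf E^{[h]}_Mg)\|_{L^p(Y)}\lesssim\|g\|_{L^p(Y;\ell^2)}.
\end{equation}
The maximal part of $\cN^\sharp$ is covered by \eqref{eq:DB}. For the other part we first reduce the number of parameters from $h$ to $k$. For $s\in\{0,\dots,H\}^h$ put $g_s:=\prod_i(\mathsf E^i_{s_i}-\mathsf E^i_{s_i+1})g$. Then
\[
\mathsf E^B_Mg_s=g_s\prod_{i\in B}\chi_i,\qquad\chi_i:=\ind{\nu_i(M)\le s_i}.
\]
Fix $s$ and any $k+1$ indices. The corresponding vectors $\gamma^i$ satisfy a nontrivial relation $\sum\lambda_i\gamma^i=0$. So $\sum\lambda_i(s_i+\frac12-\nu_i(M))$ is constant, and we may assume that it is nonpositive. Then
\[
\prod_{\lambda_i\ge0}\chi_i\prod_{\lambda_i<0}(1-\chi_i)=0\qquad\text{for all }M.
\]
This expresses the product of these $k+1$ functions $\chi_i$ through shorter products. Iterating, as in the polynomial proof of the Sauer--Shelah lemma, we get $\prod_{i\in[h]}\chi_i=\sum_{|B|\le k}c_B(s)\prod_{i\in B}\chi_i$ with $|c_B(s)|\lesssim_h1$. Hence
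\[
\mathsf E^{[h]}_Mg=\sum_{|B|\le k}\mathsf E^B_Mg^B,\qquad g^B:=\sum_sc_B(s)g_s,
\]
and $\|g^B\|_p\lesssim\|g\|_p$ by \eqref{eq:DB}. Each term is a martingale with at most $k$ parameters, composed with an order-reversing map. Such a map sends chains to reversed chains, so Proposition \ref{prop:mart} gives \eqref{eq:dyadic}.

\smallskip\noindent\textbf{Step 2.}
Put $yv:=\sum_iy_iv_i$ and $F_x(y):=F(x+yv)$. The difference of two independent uniform points of an interval of length $2^\nu$ has characteristic function $\kappa_\nu$. Therefore
\[
U_MF(x)=\EE_{y\in Y}(\mathsf E^{[h]}_MF_{x-yv})(y).
\]
By convexity, translation in $x$ and \eqref{eq:dyadic},
\[
\|\cN^\sharp(U_MF)\|_p^p\le\sum_x\|\cN^\sharp(\mathsf E^{[h]}_MF_x)\|_{L^p(Y)}^p\lesssim\sum_x\|F_x\|^p_{L^p(Y;\ell^2)}=\|F\|_p^p.\qedhere
\]
\end{proof}

\subsection{Major arc cutoffs}
For $l\ge1$ let $\Sigma_l\subset\TT$ be the set of fractions with denominator at most $2^l$. It is $4^{-l}$-separated and has at most $4^l$ elements. Put $\Sigma_0:=\emptyset$ and
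\[
\pi_{l,\nu}(z):=\sum_{\theta\in\Sigma_l}\eta(2^\nu(z-\theta)).
\]
We use the scalar, one-dimensional case of the Ionescu--Wainger theorem for canonical fractions, due to Kosz, Mirek, Peluse, Wan and Wright \cite[Section 3]{KMPWW}; see also \cite{KMSZ}.

\begin{theorem}\label{thm:IW}
Let $p_0\in2\ZZ_+$ and $p\in[p_0',p_0]$. If $\psi$ is supported in $\{|z|\le(4p_02^{lp_0})^{-1}\}$, then
\[
\Big\|T\Big[\sum_{\theta\in\Sigma_l}\psi(\cdot-\theta)\Big]\Big\|_{\ell^p(\ZZ)\to\ell^p(\ZZ)}\lesssim2^{\eps l}\,\|T[\psi]\|_{L^{p_0}(\RR)\to L^{p_0}(\RR)}.
\]
\end{theorem}

For the rest of this section we fix such $p_0$ and $p$, an integer $l\ge1$, and
\[
K:=2p_0+2+5kd_0|\Gamma|.
\]
Theorem \ref{thm:IW} applies to functions supported in $\{|z|\le2^{-Kl}\}$. Note that $K$ does not depend on $\eps$. By Khintchine's inequality, we may bound a square function by bounding signed sums of its multipliers.

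\begin{lemma}\label{lem:cutoff}
Let $\gamma\in\Gamma$, $c\in\ZZ$ and $\nu=\gamma\cdot n+c$. Then $\|\ind{\nu\ge Kl}\,\pi_{l,\nu}(\xi_\gamma)\|_{\cA_p}\lesssim2^{\eps l}$.
\end{lemma}

\begin{proof}
Put $\nu_0:=Kl$ and $\nu_1:=\nu_0+4^l$. On the convex set $\{\nu_0\le\nu<\nu_1\}$ write
\[
\pi_{l,\nu}=\pi_{l,\nu_0}+\sum_{0\le a<2l}\big(\pi_{l,\nu^{(a)}}-\pi_{l,\nu^{(a+1)}}\big),\qquad\nu^{(a)}:=\nu_0+2^a\lfloor2^{-a}(\nu-\nu_0)\rfloor.
\]
The $a$-th term is an atom with labelling $\nu^{(a)}$ and no factors. Distinct labels give disjoint intervals $[\nu^{(a+1)},\nu^{(a)})$. So a signed sum of its multipliers is the periodization over $\Sigma_l$ of a function
\[
\sum_{j\ge\nu_0}c_j\big(\eta(2^{j+1}z)-\eta(2^jz)\big),\qquad|c_j|\le1.
\]
By Mikhlin's theorem and Theorem \ref{thm:IW}, each of these $2l+1$ atoms has norm $O(2^{\eps l})$.

Let $Q:=(2^l)!$ and $b:=\lceil\log_2Q\rceil\le4^l$. Since $Q\Sigma_l\subset\ZZ$, for $\nu\ge\nu_1$ we have
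\[
\pi_{l,\nu}(z)=\pi_{l,\nu_1}(z)\kappa_{\nu-b}(Qz)+\sum_{\theta\in\Sigma_l}\psi_\nu(z-\theta),\qquad\psi_\nu(z):=\eta(2^\nu z)-\eta(2^{\nu_1}z)\kappa_{\nu-b}(Qz).
\]
The first term is an atom with one factor, and the second is an atom with labelling $\nu$. For $|z|\le1/2$ and $j\ge0$,
\[
|1-\kappa_j(z)|+|z\kappa_j'(z)|\lesssim2^j|z|,\qquad|\kappa_j(z)|+|z\kappa_j'(z)|\lesssim(2^j|z|)^{-1}.
\]
Hence $|\psi_\nu(z)|+|z\psi_\nu'(z)|\lesssim\min(2^\nu|z|,(2^\nu|z|)^{-1})$, and the same two theorems finish the proof.
\end{proof}

\subsection{Profiles}
Let $\Lambda\subseteq\Gamma$, possibly empty. A \emph{profile of level $l$} is a collection $\sigma=(\sigma^\theta)_{\theta\in\Sigma_l^\Lambda}$ of smooth functions supported in $[-2^l,2^l]^\Lambda$. Here $\Sigma_l^\Lambda$ is the Cartesian power. On the set $\{\un\ge(K+3)l\}$ a profile defines the family
\[
\langle\sigma\rangle_M(\xi):=\sum_\theta\sigma^\theta\big((2^{\gamma\cdot n}(\xi_\gamma-\theta_\gamma))_{\gamma\in\Lambda}\big).
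\]
Let $\mathsf R_\gamma$ be the operation of setting $\zeta_\gamma=0$. For $D\subseteq\Lambda$ define a function on $\RR^D$ by
\[
\sigma_D^\theta:=\prod_{\gamma\in D}(\mathrm{Id}-\eta(\zeta_\gamma)\mathsf R_\gamma)\prod_{\gamma\in\Lambda\setminus D}\mathsf R_\gamma\,\sigma^\theta.
\]
It is supported in $[-2^l,2^l]^D$ and vanishes on each coordinate hyperplane. Moreover, $\sigma^\theta=\sum_D\sigma^\theta_D\prod_{\gamma\in\Lambda\setminus D}\eta(\zeta_\gamma)$. For $\nu\in\ZZ^D$ with all $\nu_\gamma\ge(K+3)l$ put
\[
\ft_{D,\nu}[\sigma](\xi):=\sum_\theta\chi(\xi-\theta)\,\sigma^\theta_D\big((2^{\nu_\gamma}(\xi_\gamma-\theta_\gamma))_{\gamma\in D}\big),\qquad\chi(\zeta):=\prod_{\gamma\in\Lambda}\eta(2^{Kl}\zeta_\gamma).
\]
The terms with different $\theta$ have disjoint supports, so
\begin{equation}\label{eq:IE}
\langle\sigma\rangle_M(\xi)=\sum_{D\subseteq\Lambda}\ft_{D,(\gamma\cdot n)_{\gamma\in D}}[\sigma](\xi)\prod_{\gamma\in\Lambda\setminus D}\pi_{l,\gamma\cdot n}(\xi_\gamma).
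\end{equation}
Let $|\sigma|_p$ be the maximum over $D$ of the $\ell^p\to\ell^p(\ell^2)$ norm of $f\mapsto(T[\ft_{D,\nu}[\sigma]]f)_\nu$. Write $\bar p:=\min(p,2)$.

\begin{lemma}\label{lem:glue}
Let $B\subseteq\{\un\ge(K+3)l\}$ be convex, let $b$ be a map on $B$, and let a profile $\sigma_\iota$ be given for each value $\iota$ of $b$. Suppose that for every $D\subseteq\Lambda$, either all $(\sigma_\iota)_D$ vanish or $M\mapsto((\gamma\cdot n)_{\gamma\in D},b(M))$ is a labelling of $B$. Then
\[
\|\ind B\langle\sigma_{b(M)}\rangle_M\|_{\cA_p}\lesssim2^{\eps l}\Big(\sum_\iota|\sigma_\iota|_p^{\bar p}\Big)^{1/\bar p}.
\]
If $p=2$, the profiles may depend measurably on $(\xi_\gamma)_{\gamma\in\Gamma\setminus\Lambda}$, with $|\sigma_\iota|_2$ replaced by its supremum over these variables.
\end{lemma}

\begin{proof}
In \eqref{eq:IE}, Lemma \ref{lem:cutoff} controls the cutoffs, and the remaining factor is an atom. Its square function is bounded by means of $\|(\sum_\iota|F_\iota|^2)^{1/2}\|_p^{\bar p}\le\sum_\iota\|F_\iota\|_p^{\bar p}$. The last assertion follows from Plancherel's theorem.
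\end{proof}

Our profiles come from complex measures $\rho_1,\dots,\rho_k$ on $\widehat\ZZ\times[0,2]$, where $\widehat\ZZ$ is the ring of profinite integers. With $\eta_l(\zeta):=\prod_{\gamma\in\Lambda}\eta(2^{-l}\zeta_\gamma)$, define
\begin{align*}
\sigma[\rho_1,\dots,\rho_k]^\theta(\zeta)&:=\eta_l(\zeta)\int e(\theta\cdot a^\Lambda+\zeta\cdot t^\Lambda)\prod_id\rho_i(a_i,t_i),\\
[\rho]&:=\sup\big\{|\rho((r+q\widehat\ZZ)\times[0,u])|:\ r\in\ZZ,\ 1\le q\le2^{|\Gamma|l},\ u\in[0,2]\big\}.
\end{align*}

\begin{lemma}\label{lem:crude}
There is $C_0=C_0(k,d_0)$ such that $|\sigma[\rho_1,\dots,\rho_k]|_p\lesssim2^{C_0l}\prod_i[\rho_i]$. The same holds if each $\sigma^\theta$ is multiplied by a smooth function of $C^{|\Gamma|}$ norm $O(1)$.
\end{lemma}

\begin{proof}
Each $\theta$ has a common denominator $q\le2^{|\Gamma|l}$. Splitting each $a_i$ into classes modulo $q$ and integrating by parts once in each $t_i$ gives $\|\sigma^\theta\|_{C^{|\Gamma|}}\lesssim q^k2^{kl}\prod_i[\rho_i]$. Since $\sigma^\theta_D$ vanishes on the coordinate hyperplanes,
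\[
|\zeta^\alpha\partial^\alpha\sigma_D^\theta(\zeta)|\lesssim\|\sigma^\theta\|_{C^{|\Gamma|}}\prod_{\gamma\in D}|\zeta_\gamma|\ind{|\zeta_\gamma|\le2^l},\qquad\alpha\in\{0,1\}^D.
\]
So every signed sum of the dyadic dilates of $\sigma^\theta_D$ is a Marcinkiewicz multiplier with norm $O(2^{|D|l}\|\sigma^\theta\|_{C^{|\Gamma|}})$. Its product with $\chi$ has small support, and is therefore also an $\ell^p$ multiplier \cite[Proposition 2.1]{MSW}. It remains to sum over the at most $4^{|\Gamma|l}$ values of $\theta$.
\end{proof}

\section{Multi-parameter circle method: Proof of Theorem \ref{thm:main}}\label{sec:circle}

By Lemma \ref{lem:W} it suffices to show that
\begin{equation}\label{eq:goal}
\|\cN^*(A_M^Pf)\|_p\lesssim\|f\|_p,\qquad1<p<\infty,
\end{equation}
for every $P$ of degree at most $d_0$ in each variable. Up to a translation, $A_M^P$ is the ergodic average along $m\mapsto m^\Gamma$ for an action of $\ZZ^\Gamma$ on $\ZZ^d$ by shifts. By transference we may thus take $P(m)=m^\Gamma$, and the constant will depend neither on $d$ nor on the coefficients. Put
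\[
m_M(\xi):=\EE_{m\in[M_1]\times\dots\times[M_k]}e(\xi\cdot m^\Gamma),\qquad\Pi^l_M(\xi):=\prod_{\gamma\in\Gamma}\pi_{l,\gamma\cdot n-l}(\xi_\gamma).
\]
Note that $\Pi^0_M=0$.

\subsection{Key estimates}
In Section \ref{sec:major} we prove that for each $p\in(1,\infty)$ there are $C_p,c_p>0$ with
\begin{equation}\label{eq:major}
\|\ind{\un\ge C_pl}\,m_M(\Pi_M^l-\Pi_M^{l-1})\|_{\cA_p}\lesssim2^{-c_pl},\qquad l\ge1.
\end{equation}
In Section \ref{sec:minor} we prove that there are $C_*,c,l_0>0$, depending only on $k$ and $d_0$, with
\begin{equation}\label{eq:minor}
\|\ind{\un\ge C_*l}\,m_M(1-\Pi_M^l)\|_{\cA_2}\lesssim2^{-cl},\qquad l\ge l_0.
\end{equation}
By (A1) and (A2), both estimates persist if $C_p$ or $C_*$ is increased. We shall twice use the following telescoping identity, valid for $C\in\ZZ_+$ and $l\in\NN$:
\begin{equation}\label{eq:tele}
\ind{\un\ge Cl}(1-\Pi^l_M)=\sum_{l'>l}\ind{\un\ge Cl'}(\Pi_M^{l'}-\Pi_M^{l'-1})+\sum_{j\ge Cl}\ind{\un=j}\big(1-\Pi_M^{\lfloor j/C\rfloor}\big).
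\end{equation}

\subsection{Freezing the shortest side}
The set $\{\un=j\}$ is a disjoint union of $k$ convex sets. After a permutation of the coordinates, each of them lies in the convex set $B_j:=\{n_1=\un=j\}$. Write $M=(M_1,M')$. Then
\begin{equation}\label{eq:freeze}
\ind{B_j}(M)A^P_M=\EE_{x\in[2^{j+1}]}w_x(M)A_{M'}^{P(x,\cdot)},\qquad w_x(M):=\frac{2^{j+1}}{M_1}\ind{x\le M_1}\ind{B_j}(M).
\end{equation}
The weight $w_x$ takes finitely many values, all in $[0,2]$, and its superlevel sets are convex. So it is a combination of indicators of convex sets, with positive coefficients of sum at most $2$.

\subsection{Proof of \eqref{eq:goal}, assuming \eqref{eq:major} and \eqref{eq:minor}}
We use induction on $k$. For $k=0$ the average is a single translation and \eqref{eq:goal} is trivial. Choose $u\in(1,\infty)$ such that $p=2$ or $p$ lies strictly between $2$ and $u$. Fix an integer $C\ge\max(C_2,C_p,C_u,C_*)$, and multiply \eqref{eq:tele} with $l=0$ by $m_M$.

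The first sum is controlled by \eqref{eq:major} and Proposition \ref{prop:transfer}. The second has the terms
\[
\mathfrak e^j_M:=\ind{\un=j}\,m_M-\ind{\un=j}\,m_M\Pi_M^{\lfloor j/C\rfloor}.
\]
The operator $f\mapsto\cN^*(T[\mathfrak e^j_M]f)$ is bounded on $\ell^2$ and on $\ell^u$, uniformly in $j$. For the first part of $\mathfrak e^j$ this follows from \eqref{eq:freeze}, Lemma \ref{lem:label} and the induction hypothesis. For the second part it follows by summing \eqref{eq:major}. For large $j$, \eqref{eq:minor} and Proposition \ref{prop:transfer} improve the $\ell^2$ bound to $O(2^{-cj/C})$. By interpolation the $\ell^p$ norms decay geometrically in $j$, and \eqref{eq:goal} follows.\qed

\section{Multi-parameter circle method: Proof of inequality (\ref{eq:major})}\label{sec:major}

Choose $p_0\in2\ZZ_+$ with $p\in(p_0',p_0)$. We use profiles of level $l$ with $\Lambda=\Gamma$, on the set $B:=\{\un\ge C_pl\}$, where $C_p\ge K+3$ is to be chosen.

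\subsection{Decomposition of the averaging measures}
For a single side length $X\in\ZZ_+$, put $\nu:=\lfloor\log_2X\rfloor$, $v:=2^{-\nu}X\in[1,2)$ and $v_s=v_s(X):=2^{-s}\lfloor2^sv\rfloor$. Let
\[
\mu_X:=\EE_{x\in[X]}\delta_{(x,2^{-\nu}x)},
\]
and let $\bar\mu_v$ be the product of the Haar probability on $\widehat\ZZ$ and the uniform probability on $[0,v]$. Then $\mu_X=\sum_{s\in\NN\cup\{\infty\}}\rho_X^s$, with finitely many nonzero terms, where
\[
\rho^0_X:=\bar\mu_1,\qquad\rho^s_X:=\bar\mu_{v_s}-\bar\mu_{v_{s-1}}\quad(1\le s<\infty),\qquad\rho^\infty_X:=\mu_X-\bar\mu_v.
\]
For finite $s$ the measure $\rho^s_X$ is determined by $b^s(X):=v_s$, which takes $2^s$ values. Put $b^\infty(X):=X$. Writing $\|\rho\|$ for the total variation, we have
\begin{equation}\label{eq:rho}
[\rho^s_X]\le\|\rho^s_X\|\le2^{1-s}\quad(s<\infty),\qquad[\rho_X^\infty]\lesssim X^{-1}.
\end{equation}
The last bound holds because $(0,y]$ contains $y/q+O(1)$ members of each class modulo $q$.

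Let $\omega^\theta:=1-\ind{\theta\in\Sigma_{l-1}^\Gamma}\,\eta_{l-1}$. Since $\eta_l\eta_{l-1}=\eta_{l-1}$, on $B$ we have the exact identity
\begin{equation}\label{eq:expand}
m_M(\Pi^l_M-\Pi^{l-1}_M)=\big\langle\omega\,\sigma[\mu_{M_1},\dots,\mu_{M_k}]\big\rangle_M=\sum_{s\in(\NN\cup\{\infty\})^k}\big\langle\omega\,\sigma[\rho^{s_1}_{M_1},\dots,\rho^{s_k}_{M_k}]\big\rangle_M.
\end{equation}

For fixed $s$, Lemma \ref{lem:glue} applies with $b(M):=(b^{s_i}(M_i))_{i\in[k]}$. To see this, fix $D$. Suppose first that some $i$ with $1\le s_i<\infty$ has $\gamma_i=0$ for all $\gamma\in D$. Then the integrand defining $\sigma_D$ does not depend on $t_i$, and so $\sigma_D=0$. Otherwise, take $M\preceq M'$ with the same value of $(\gamma\cdot n)_{\gamma\in D}$. Then $n_i(M)=n_i(M')$ whenever $1\le s_i<\infty$. So every $b^{s_i}$ is monotone between $M_i$ and $M_i'$, and the fibres in the lemma are convex.

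\subsection{Error terms}
Suppose that $s_i=\infty$ for exactly $a\ge1$ indices. By Lemmas \ref{lem:glue} and \ref{lem:crude} and by \eqref{eq:rho}, the corresponding term of \eqref{eq:expand}, restricted to $B$, has $\cA_p$ norm
\[
\lesssim2^{(C_0+1)l}\Big(\sum_{X\ge2^{C_pl}}X^{-\bar p}\Big)^{a/\bar p}\prod_{s_i<\infty}2^{-s_i(1-1/\bar p)}.
\]
Since $\bar p>1$, the sum over all such $s$ is $O(2^{-l})$ once $C_p$ is large enough.

\subsection{Main terms}
Let $s\in\NN^k$, put $|s|:=\sum_is_i$, and let $\sigma$ be one of the $2^{|s|}$ corresponding profiles. We shall prove
\begin{equation}\label{eq:two}
|\sigma|_2\lesssim2^{-\delta_0l/3},\qquad|\sigma|_u\lesssim2^{\eps l}2^{-|s|}\quad\text{for }u\in[p_0',p_0].
\end{equation}
Interpolation then gives $|\sigma|_p\lesssim2^{-c'l}$ for some $c'>0$. Fix $\vartheta\in(1/\bar p,1)$. A geometric mean with the second bound gives $|\sigma|_p\lesssim2^{-c''l-\vartheta|s|}$ for some $c''>0$. By Lemma \ref{lem:glue}, the main terms contribute
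\[
\lesssim2^{(\eps-c'')l}\sum_{s\in\NN^k}2^{-(\vartheta-1/\bar p)|s|}\lesssim2^{-c''l/2},
\]
which proves \eqref{eq:major}.

\begin{proof}[Proof of \eqref{eq:two}]
\textbf{Step 1.} The function $\sigma^\theta$ is a signed sum of at most $2^k$ functions
\[
\omega^\theta(\zeta)\eta_l(\zeta)G(\theta)\int_{[0,1]^k}e\Big(\sum_\gamma\zeta_\gamma v^\gamma t^\gamma\Big)dt,\qquad v\in[1,2)^k.
\]
If $\omega^\theta(\zeta)\ne0$, then either the denominator of $\theta$ or $|\zeta|$ is $\gtrsim2^l$. So $|\sigma^\theta|\lesssim2^{-\delta_0l}$ by \eqref{eq:decay}. Also $|\nabla\sigma^\theta|\lesssim1$. Both bounds pass to $\sigma_D^\theta$, which vanishes on the coordinate hyperplanes. Hence
\[
|\sigma^\theta_D(\zeta)|^2\lesssim2^{-\delta_0l}\prod_{\gamma\in D}\min(1,|\zeta_\gamma|)^{1/|D|}\ind{|\zeta_\gamma|\le2^l}.
\]
Thus $\sum_\nu|\ft_{D,\nu}[\sigma]|^2\lesssim l^{|D|}2^{-\delta_0l}$ pointwise, and Plancherel's theorem gives the first bound.

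\smallskip\noindent\textbf{Step 2.} The profile $\sigma$ is an integral, against a measure of total variation $O(2^{-|s|})$, of the profiles
\[
\tilde\sigma^\theta(\zeta)=\ind{\theta\in\Sigma_{l'}^\Gamma}\,G(\theta)\eta_{l'}(\zeta)e(\zeta\cdot t^\Gamma),\qquad t\in[0,2]^k,\quad l'\in\{l-1,l\}.
\]
So it suffices to show that $|\tilde\sigma|_u\lesssim2^{\eps l}$. With $\psi_\gamma(z):=e(t^\gamma z)\eta(2^{-l'}z)-\eta(z)$, we have
\begin{equation}\label{eq:factor}
\ft_{D,\nu}[\tilde\sigma](\xi)=\mathfrak g(\xi)\prod_{\gamma\in D}\sum_{\theta\in\Sigma_{l'}}\psi_\gamma(2^{\nu_\gamma}(\xi_\gamma-\theta)),\qquad\mathfrak g(\xi):=\sum_{\theta\in\Sigma_{l'}^\Gamma}G(\theta)\chi(\xi-\theta).
\end{equation}
Clearly $\sum_j|\psi_\gamma(2^jz)|\lesssim l$. The inverse Fourier transform $\phi$ of $\psi_\gamma$ satisfies $\int(1+|x|)|\phi(x)|\,dx\lesssim1$ and $\|\phi'\|_1\lesssim2^l$. So the kernel of any signed sum $\sum_j\pm\psi_\gamma(2^jz)$ satisfies H\"ormander's condition with constant
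\[
\lesssim\sup_{y\ne0}\sum_{j\in\ZZ}\min(2^{l-j}|y|,\,1,\,2^j/|y|)\lesssim l.
\]
Such a sum is therefore an $L^{p_0}(\RR)$ multiplier of norm $O(l)$. By Theorem \ref{thm:IW}, and Khintchine's inequality in each $\nu_\gamma$, the product over $D$ in \eqref{eq:factor} has a square function of norm $O(2^{\eps l})$ on $\ell^u$.

\smallskip\noindent\textbf{Step 3.} It remains to bound $T[\mathfrak g]$. Let $X:=2^{3|\Gamma|l}$ and $M^0:=(X,\dots,X)$. Then $|m_{M^0}(\theta)-G(\theta)|\lesssim2^{|\Gamma|l}/X=4^{-|\Gamma|l}$. For $m\in[X]^k$, the kernel of $(e(\zeta\cdot m^\Gamma)-1)\chi(\zeta)$ has $\ell^1$ norm $\lesssim X^{kd_0}2^{-Kl}\le4^{-|\Gamma|l}$. Summing over $\theta$, we see that
\[
\mathfrak g(\xi)-m_{M^0}(\xi)\prod_{\gamma\in\Gamma}\pi_{l',Kl}(\xi_\gamma)
\]
has a kernel of $\ell^1$ norm $O(1)$. Since $T[m_{M^0}]$ is a contraction, Theorem \ref{thm:IW} gives $\|T[\mathfrak g]\|_{\ell^u\to\ell^u}\lesssim2^{\eps l}$.
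\end{proof}

\section{Multi-parameter circle method: Proof of inequality (\ref{eq:minor})}\label{sec:minor}

In this section $p=p_0=2$, and $l$ is large in terms of $k$ and $d_0$. We use induction on $k$; no hypothesis is needed when $k=1$. Let $C_*\ge K+3$ be an integer at least as large as the constants $C_2$ in \eqref{eq:major} for $k$ and $k-1$ parameters, and as the constant in \eqref{eq:minor} for $k-1$ parameters.

\subsection{Reduction to one frequency coordinate}
By \eqref{eq:tele} and \eqref{eq:major}, it suffices to prove \eqref{eq:minor} with $\ind{\un=j}$ in place of $\ind{\un\ge C_*l}$, uniformly in $j\ge C_*l$. By symmetry we may replace this set by $B:=B_j$. Abbreviate $\pi^l_\gamma:=\pi_{l,\gamma\cdot n-l}(\xi_\gamma)$, and order $\Gamma$ linearly. Then
\begin{equation}\label{eq:onecoord}
1-\Pi_M^l=\sum_{\gamma}(1-\pi^l_\gamma)\prod_{\tilde\gamma<\gamma}\pi^l_{\tilde\gamma}.
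\end{equation}
By Lemma \ref{lem:cutoff} it is enough to prove, for each $\gamma=(\gamma_1,\gamma')\in\Gamma$ and some $c>0$, that
\begin{equation}\label{eq:single}
\|\ind B\,m_M(1-\pi^l_\gamma)\|_{\cA_2}\lesssim2^{-cl},\qquad j\ge C_*l.
\end{equation}
For $\gamma'\in\{0,\dots,d_0\}^{k-1}$ we write $R_{\gamma'}(x):=\sum_i\xi_{(i,\gamma')}x^i$, the sum being over all $i$ with $(i,\gamma')\in\Gamma$.

\subsection{Proof of \eqref{eq:single} when $\gamma'\ne0$}
Here $k\ge2$. Let $\Gamma'$, $m'$ and $\Pi'$ be the analogues of $\Gamma$, $m$ and $\Pi$ in the last $k-1$ parameters. The map $\Phi_x\xi:=(R_{\tilde\gamma}(x))_{\tilde\gamma\in\Gamma'}$ is an automorphism of $\TT^\Gamma$ followed by a coordinate projection. By \eqref{eq:freeze},
\[
\ind B\,m_M(\xi)(1-\pi^l_\gamma)=\EE_{x\in[2^{j+1}]}w_x(M)\,e(R_0(x))\,m'_{M'}(\Phi_x\xi)\,(1-\pi^l_\gamma).
\]
Let $l':=\lfloor c_1l\rfloor$, where $c_1=c_1(d_0)>0$ is small, and split $m'=m'(1-\Pi'^{\,l'})+m'\Pi'^{\,l'}$. By the induction hypothesis, (A1)--(A3) and Lemma \ref{lem:cutoff}, the first part contributes $O(2^{\eps l-c'l'})$ for some $c'>0$.

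For each $x$, the second part gives a family of norm $O(2^{\eps l})$, as we see by summing \eqref{eq:major}. This family vanishes outside the set
\[
\mathcal E_x:=\bigcup_{\nu\ge j}\big\{\xi:\ \pi_{l',\nu-l'}(R_{\gamma'}(x))\ne0,\ \ \pi_{l,\gamma_1j+\nu-l}(\xi_\gamma)\ne1\big\},
\]
which does not depend on $M$. We claim that
\begin{equation}\label{eq:rigid}
\EE_{x\in[2^{j+1}]}\ind{\mathcal E_x}(\xi)\le2^{-l'}\qquad\text{for all }\xi.
\end{equation}
Given this, (A4) bounds the second contribution by $O(2^{\eps l-l'/2})$, and \eqref{eq:single} follows on taking $\eps$ small.

Suppose that \eqref{eq:rigid} fails at $\xi$. Let $\nu\ge j$ be the least integer with $\pi_{l,\gamma_1j+\nu-l}(\xi_\gamma)\ne1$. Whenever $\xi\in\mathcal E_x$, the point $R_{\gamma'}(x)$ lies within $2^{l'-\nu}$ of $\Sigma_{l'}$. So there is one $\theta\in\Sigma_{l'}$ such that $\|R_{\gamma'}(x)-\theta\|\le2^{l'-\nu}$ for a proportion at least $8^{-l'}$ of $x\in[2^{j+1}]$.

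Since $\nu\ge j\ge l$ and $c_1$ is small, Lemma \ref{lem:vino} applies to $R_{\gamma'}-\theta$. After multiplying by the denominator of $\theta$, it gives
\[
1\le q\le2^{C'l'},\qquad\|q\xi_\gamma\|\le2^{C'l'-\nu-\gamma_1j},
\]
with $C'=C'(d_0)$. We may assume that $C'l'\le l-2$. Then $\pi_{l,\gamma_1j+\nu-l}(\xi_\gamma)=1$, a contradiction.

\subsection{Proof of \eqref{eq:single} when $\gamma'=0$}
Let $\Lambda$ consist of those elements of $\Gamma$ whose last $k-1$ coordinates are not all zero. Put $l'':=\lfloor c_2l\rfloor$, where $0<c_2\le1/(3|\Gamma|)$ is chosen below, and let $\Pi'':=\prod_{\tilde\gamma\in\Lambda}\pi^{l''}_{\tilde\gamma}$. Expand $1-\Pi''$ as in \eqref{eq:onecoord}. The previous case at level $l''$ and Lemma \ref{lem:cutoff} give
\[
\|\ind B\,m_M(1-\Pi'')(1-\pi^l_\gamma)\|_{\cA_2}\lesssim2^{\eps l-cl''},
\]
which is acceptable for small $\eps$. If $k=1$, then $\Lambda=\emptyset$ and this term vanishes.

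For the remaining term we use profiles of level $l''$ on $\RR^\Lambda$. On $B$ we have
\[
m_M\Pi''(1-\pi^l_\gamma)=\big\langle\sigma[\tilde\mu_{M_1},\mu_{M_2},\dots,\mu_{M_k}]\big\rangle_M,
\]
where, for $2^j\le X<2^{j+1}$,
\[
\tilde\mu_X:=\big(1-\pi_{l,\gamma_1j-l}(\xi_\gamma)\big)\,\EE_{x\in[X]}e(R_0(x))\,\delta_{(x,2^{-j}x)}.
\]
These measures depend only on the frequency variables outside $\Lambda$. Let $C$ be the constant of Proposition \ref{prop:weyl}, and put $c_3:=1/(3C)$. We claim that
\begin{equation}\label{eq:small}
[\tilde\mu_X]\le2^{-c_3l}.
\end{equation}
Suppose not. The indicator of a class modulo $q$ is an average of characters with unimodular coefficients. So there are $q\le2^{|\Gamma|l''}\le2^{l/3}$, $a\in\ZZ$ and $X'\le X$ with
\[
\Big|\sum_{x\in[X']}e(R_0(x)+ax/q)\Big|\ge2^{j-c_3l}.
\]
Proposition \ref{prop:weyl} gives $q'\le2^{C+l/3}$ with $\|qq'\xi_\gamma\|\le2^{C+2l/3-\gamma_1j}$. As $l$ is large, this forces $\pi_{l,\gamma_1j-l}(\xi_\gamma)=1$. Then $\tilde\mu_X=0$, a contradiction.

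Now decompose $\mu_{M_2},\dots,\mu_{M_k}$ as in Section \ref{sec:major}. In the first variable write $\tilde\mu_{M_1}=\sum_{s=0}^j\tilde\rho^{\,s}$, where
\[
\tilde\rho^{\,0}:=\tilde\mu_{2^j},\qquad\tilde\rho^{\,s}:=\tilde\mu_{2^jv_s(M_1)}-\tilde\mu_{2^jv_{s-1}(M_1)}.
\]
The measure $\tilde\rho^{\,s}$ is determined by $v_s(M_1)$, which takes $2^s$ values and is monotone on $B$. Its total variation is $O(2^{-s})$, so \eqref{eq:small} gives $[\tilde\rho^{\,s}]\lesssim\min(2^{-s},2^{-c_3l})$. The hypothesis of Lemma \ref{lem:glue} holds by the argument following \eqref{eq:expand}. That lemma, Lemma \ref{lem:crude} and \eqref{eq:rho} yield
\begin{align*}
\|\ind B\,m_M\Pi''(1-\pi^l_\gamma)\|_{\cA_2}
&\lesssim2^{(C_0+1)l''}\Big(\sum_{s\ge0}2^{s/2}\min(2^{-s},2^{-c_3l})\Big)\Big(\sum_{s\ge0}2^{-s/2}+\Big(\sum_{X\ge1}X^{-2}\Big)^{1/2}\Big)^{k-1}\\
&\lesssim2^{(C_0+1)l''-c_3l/2}.
\end{align*}
Neither $C_0$ nor $c_3$ depends on $c_2$, so we may require $(C_0+1)c_2\le c_3/4$. This proves \eqref{eq:single}, and hence \eqref{eq:minor}. The proof of Theorem \ref{thm:main} is complete.\qed

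\end{document}
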